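\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}{Question}[section]
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}

\title{A lower bound of order $t\log t/\log\log t$ for the number of positive solutions of a trinomial and a $t$-nomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct pairs of polynomials in two variables, one with three monomials and the other with $t$, that have at least $(1-o(1))\,t\log t/\log\log t$ nondegenerate positive common zeros. Kushnirenko's conjectured bound for such pairs is $2t-2$, so it fails by an almost logarithmic factor. The construction uses exponential sums whose terms are switched on at prescribed points. We also prove that these sums have $O(t\log t)$ sign changes, so that no better choice of them can gain more than a factor of order $\log\log t$. In particular, a rank 1 power-law network with two species and $t$ reactions can have $\Omega(t\log t/\log\log t)$ compatible equilibria, whereas mass action allows at most $2t-2$ nondegenerate ones.
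\end{abstract}

\section{Introduction}

By Descartes' rule of signs, a polynomial in one variable with $t$ monomials has at most $t-1$ positive roots, whatever its degree. Finding the right analogue for systems is the central problem of fewnomial theory \cite{Kho91,BS07}. It is also the problem one meets when counting the equilibria of a reaction network from its number of reactions.

Kushnirenko proposed that $n$ polynomials in $n$ variables, with $t_1,\ldots,t_n$ monomials, have at most $(t_1-1)\cdots(t_n-1)$ nondegenerate positive common zeros. Haas disproved this with two trinomials that have five such zeros \cite{Haas02}. This left open how far the proposed bound is from the truth \cite{Sot03}.

In the plane, a binomial equation can be eliminated, so the first case not covered by Descartes' rule is that of a trinomial and a polynomial with $t$ monomials. Let $S(t)$ be the largest number of nondegenerate positive solutions of such a system. Kushnirenko's bound for it is $2t-2$. The problem of estimating $S(t)$ goes back to Li, Rojas and Wang \cite{LRW03}, and its order of growth is unknown; see El Hilany and Tavenas \cite{ET24}. We address the following part of it.

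\begin{question}\label{q:1}
Is $S(t)=O(t)$? If not, by how large a factor can Kushnirenko's bound be exceeded?
\end{question}

We prove that
\begin{equation}\label{eq:headline}
S(t)\ \ge\ (1-o(1))\,\frac{t\log t}{\log\log t}\qquad (t\to\infty),
\end{equation}
where $\log$ is the natural logarithm. Thus $S(t)$ is not linear, and the factor is at least of order $\log t/\log\log t$. We obtain \eqref{eq:headline} from a simpler extremal problem about truncated exponential sums, whose order we determine up to a factor $\log\log t$. We do not determine the order of $S(t)$ itself.

A linear bound does hold in an important special case: Avenda\~no proved one when the trinomial defines a line \cite{Ave09}. In general the best published upper bound is cubic in $t$ \cite{ET24}, and the published lower bounds that we know of are linear. Section \ref{sec:disc} reviews these results.

Our strategy resembles that of the classification of multistationarity in rank 1 reaction networks by Pantea and Voitiuk \cite{PV22}. They restrict the rate function to a line, obtain simple roots for a small network by unfolding a degenerate root, and then keep these roots while reactions and species are added. They need this procedure to produce two roots. Here a similar one is iterated. Each round adds reactions in such a way that the existing sign pattern is repeated several times and a new root of very high multiplicity appears. A second species, added at the end, switches the reactions on in the required order.

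Section \ref{sec:back} recalls fewnomial systems and rank 1 networks. Section \ref{sec:trunc} introduces truncated exponential sums and two lemmas on divided differences. Section \ref{sec:main} contains the main result (Theorem \ref{thm:main}), examples and a comparison with earlier work. The theorem is proved in Section \ref{sec:proofs}.

\section{Background}\label{sec:back}

\subsection{Fewnomial systems}

A \emph{$t$-nomial} is a polynomial in $\R[x,y]$ with at most $t$ monomials, and a \emph{trinomial} is a $3$-nomial. A solution of $f=g=0$ is \emph{positive} if it lies in $\R^2_{>0}$. It is \emph{nondegenerate} if $f_xg_y-f_yg_x$ does not vanish there.

\begin{defn}
$S(t)$ is the maximum number of nondegenerate positive solutions of $f=g=0$, taken over all trinomials $f$ and all $t$-nomials $g$.
\end{defn}

This number is finite by Khovanskii's theorem \cite{Kho91}. All our systems have the form
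\begin{equation}\label{eq:system}
f=x^D+y-1,\qquad g=\sum_{k=1}^t c_k\,x^{p_k}y^{b_k},
\end{equation}
with integers $D\ge1$ and $p_k,b_k\ge0$. Eliminating $y$ gives
\begin{equation}\label{eq:G}
G(x)=g(x,1-x^D)=\sum_{k=1}^t c_k\,x^{p_k}(1-x^D)^{b_k},\qquad 0<x<1.
\end{equation}
On the curve $f=0$ we have $f_xg_y-f_yg_x=Dx^{D-1}g_y-g_x=-G'(x)$. The nondegenerate positive solutions of \eqref{eq:system} therefore correspond to the simple zeros of $G$ in $(0,1)$. The next lemma lets us work with signs only.

\begin{lem}\label{lem:simple}
Suppose $G$ takes nonzero values of alternating signs at $N\ge2$ successive points of $(0,1)$. Then the $c_k$ can be replaced by nonzero integers so that $G$ has at least $N-1$ zeros in $(0,1)$, and all its zeros in $(0,1)$ are simple.
\end{lem}
\begin{proof}
The $N$ signs survive small changes of the coefficients, so we may assume that $c_2,\ldots,c_t$ are nonzero rationals. Write $G=x^{p_1}(1-x^D)^{b_1}(c_1+R(x))$. The rational function $R$ does not depend on $c_1$ and has no poles in $(0,1)$. It is not constant, because $G$ changes sign, so it has finitely many critical values. Move $c_1$ slightly to a nonzero rational such that $-c_1$ is not one of them. All zeros in $(0,1)$ are now simple, and there are at least $N-1$ by the intermediate value theorem. Finally, clear denominators.
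\end{proof}

\subsection{Rank 1 networks and restriction to a line}\label{sec:networks}

A \emph{rank 1 network} with $t$ reactions consists of reactions $a_k\to a_k+\lambda_kv$, $k=1,\ldots,t$, whose reaction vectors are nonzero multiples of one vector $v$. Reaction $k$ has rate $\kappa_kx^{a_k}$, where $\kappa_k>0$. The kinetics is \emph{mass action} if the $a_k$ have nonnegative integer entries, and \emph{power-law} if real entries are allowed. Trajectories stay on lines $\eta+sv$, whose positive parts are the \emph{compatibility classes}. On such a line the dynamics is
\begin{equation}\label{eq:line}
\dot s=\sum_{k=1}^t\lambda_k\kappa_k(\eta+sv)^{a_k}.
\end{equation}
The equilibria in the class are the zeros of the right-hand side, and the nondegenerate ones are its simple zeros \cite[Section 3.1]{PV22}. After the substitution $z=x^D$, the function \eqref{eq:G} is of this type for two species on the line $x_1+x_2=1$.

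\begin{ex}\label{ex:two}
Give the reactions $X_2\to X_1$ and $X_1+2X_2\to3X_2$ the rate constants $1$ and $5$. Then $\dot x_1=x_2(1-5x_1x_2)$. The equilibria on $x_1+x_2=1$ are the solutions of $x+y-1=1-5xy=0$, namely $x=(5\pm\sqrt5)/10$. Both are nondegenerate.
\end{ex}

For integer exponents the number of zeros is controlled by the following result. We use it only for comparison.

\begin{thm}[Avenda\~no \cite{Ave09}]\label{thm:ave}
If $g$ is a $t$-nomial, then $g(z,1+z)$ is either the zero polynomial or has at most $2t-2$ positive roots.
\end{thm}

\noindent{\bf Inheritance.} The proofs in \cite{PV22} rest on theorems saying that nondegenerate multistationarity is kept when reactions or species are added without changing the rank \cite{JS13,BP18,BBH22}. We need only the elementary fact behind these theorems in rank 1: finitely many strict sign conditions survive a small perturbation.

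\section{Truncated exponential sums}\label{sec:trunc}

With one species and $u=-\log x$, the right-hand side of \eqref{eq:line} is an exponential sum in $u$. We shall see that a second species can switch each term on at any chosen value of $u$. This section sets up the resulting class of functions.

\subsection{Preliminaries}

\noindent{\bf Notation.}
\begin{itemize}
\item[1] $H(u)=1$ for $u>0$, and $H(u)=0$ for $u\le0$.
\item[2] A \emph{truncated exponential sum with $t$ terms} is a function
$$\phi(u)=\sum_{k=1}^t c_k\,e^{a_ku}H(u-v_k),\qquad c_k,a_k,v_k\in\R.$$
We call the $c_k$ its \emph{coefficients}, the $a_k$ its \emph{exponents} and the $v_k$ its \emph{knots}. Zero coefficients are allowed.
\item[3] An \emph{alternating sequence of length $N$} for a function $h$ is a sequence $u_1<\cdots<u_N$ such that the values $h(u_j)$ are nonzero and alternate in sign.
\item[4] $A(h,I)$ is the supremum of the lengths of alternating sequences for $h$ in the interval $I$. It is $0$ if there are none.
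\item[5] $T(t)$ is the supremum of $A(\phi,\R)$ over all truncated exponential sums with $t$ terms. It is nondecreasing in $t$, and we shall see that it is finite.
\end{itemize}

\begin{ex}
The sum $\phi(u)=H(u)-4e^{-u}H(u-1)$ has signs $+,-,+$ at $u=1/2,\ 6/5,\ 2$. Thus $T(2)\ge3$. Without the truncation the same two terms change sign only once. This is the mechanism behind Example \ref{ex:two}.
\end{ex}

\begin{lem}\label{lem:normal}
If $T(t)\ge N\ge1$, then there are a truncated exponential sum $\phi$ with $t$ terms and points $0<u_1<\cdots<u_N<1$ such that
\begin{itemize}
\item[(a)] the coefficients are nonzero, and the exponents are rational and pairwise distinct;
\item[(b)] the knots lie in $(0,1)$, and no $u_j$ is a knot;
\item[(c)] $(-1)^{j-1}\phi(u_j)>0$ for $j=1,\ldots,N$.
\end{itemize}
\end{lem}
\begin{proof}
Take a sum with an alternating sequence of length $N$. It is continuous from the left, so we can move the points off the knots. The class of sums with $t$ terms is closed under $\phi\mapsto-\phi$ and under increasing affine changes of $u$. This gives (b) and (c). The values $\phi(u_j)$ depend continuously on the coefficients and exponents, so a small perturbation gives (a).
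\end{proof}

We say that a sum with these properties is in \emph{normal form}.

\begin{lem}\label{lem:super}
$T(t_1+t_2)\ge T(t_1)+T(t_2)$.
\end{lem}
\begin{proof}
Let $\phi_1,\phi_2$ be in normal form, with alternating sequences of lengths $N_1,N_2$, and consider $\phi_1(u)+(-1)^{N_1}M\phi_2(u-1)$. The second summand vanishes on $(0,1)$. For large $M$ it determines the sign at the $N_2$ translated points in $(1,2)$. Together the points form an alternating sequence of length $N_1+N_2$.
\end{proof}

\subsection{Special sums from divided differences}

The \emph{weights} of distinct real numbers $\alpha_1,\ldots,\alpha_n$ are
$$w_i=\prod_{j\ne i}(\alpha_i-\alpha_j)^{-1}.$$
They are the coefficients of the divided difference at these numbers \cite{dB05}. Comparing leading coefficients in the Lagrange interpolation formula for $\alpha^r$ gives
\begin{equation}\label{eq:dd}
\sum_{i=1}^nw_i\alpha_i^r=0\quad(0\le r\le n-2),\qquad \sum_{i=1}^nw_i\alpha_i^{n-1}=1.
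\end{equation}
Hence $\sum_iw_ie^{\alpha_i(u-u_0)}$ has a zero of multiplicity $n-1$ at $u_0$. The first lemma unfolds this zero.

\begin{lem}\label{lem:unfold}
Let $n$ be even, let $\alpha_1,\ldots,\alpha_n$ be distinct with weights $w_i$, and let $u_0\in\R$. There are $\tilde w_1,\ldots,\tilde w_n$, arbitrarily close to $w_1,\ldots,w_n$, such that $\sum_i\tilde w_ie^{\alpha_i(u-u_0)}$ has an alternating sequence of length $n$ in $(u_0,\infty)$ whose first value is negative.
\end{lem}
\begin{proof}
We may take $u_0=0$. Consider the linear map that sends $(\tilde w_i)$ to the Taylor polynomial of degree $n-1$ of $\sum_i\tilde w_ie^{\alpha_iu}$ at $0$. It is bijective, because the Vandermonde determinant is nonzero. By \eqref{eq:dd} it sends $(w_i)$ to $u^{n-1}/(n-1)!$. For $\delta>0$ let $\Psi_\delta$ be the sum whose Taylor polynomial is
$$\frac1{(n-1)!}\prod_{r=1}^{n-1}(u-r\delta).$$
Its coefficients tend to $(w_i)$ as $\delta\to0$. In particular they stay bounded, so for each fixed $\xi$
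$$\Psi_\delta(\delta\xi)=\frac{\delta^{n-1}}{(n-1)!}\prod_{r=1}^{n-1}(\xi-r)+O(\delta^n).$$
For small $\delta$ the values at $\xi=\frac12,\frac32,\ldots,n-\frac12$ alternate in sign. The first has sign $(-1)^{n-1}=-1$.
\end{proof}

The second lemma gives $q$ numbers whose weights, except for the last one, are nearly a geometric progression.

\begin{lem}\label{lem:geom}
Fix $q\ge2$. For $\rho>1$ define $s_0>s_1>\cdots>s_{q-1}$ by
$$s_0=1,\qquad s_{i+1}=s_i\,\rho^{-1/(q-2-i)}\quad(0\le i\le q-3),\qquad s_{q-1}=0.$$
As $\rho\to\infty$, their weights satisfy $w_i=(-\rho)^i(1+o(1))$ for $0\le i\le q-2$.
\end{lem}
\begin{proof}
For $i<j$ we have $s_j/s_i\to0$. Hence, for $0\le i\le q-2$, we have $w_i=m_i(1+o(1))$ with
$$m_i=(-1)^i\,(s_0\cdots s_{i-1})^{-1}\,s_i^{-(q-1-i)}.$$
Now $m_0=1$, and $m_{i+1}/m_i=-(s_i/s_{i+1})^{q-2-i}=-\rho$ for $0\le i\le q-3$.
\end{proof}

\begin{ex}
For $q=4$ the numbers are $1,\ \rho^{-1/2},\ \rho^{-3/2},\ 0$. Their weights are asymptotic to $1,\ -\rho,\ \rho^2,\ -\rho^2$. The last weight makes the total zero, as \eqref{eq:dd} requires.
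\end{ex}

\section{Main result, examples, and discussion}\label{sec:main}

\subsection{Lower bounds for a trinomial and a $t$-nomial}

\begin{thm}\label{thm:main}
\
\begin{itemize}
\item[(1)] For every $t\ge1$ there is a system \eqref{eq:system} with integer coefficients and at least $T(t)-1$ nondegenerate positive solutions. Hence $S(t)\ge T(t)-1$.
\item[(2)] For every even $q\ge2$ and every integer $L\ge0$,
$$T(q^L)\ge q^{L+1}-(q-1)^{L+1}.$$
Moreover, $T(t)\ge(1-o(1))\,t\log t/\log\log t$ as $t\to\infty$.
\item[(3)] For every $t\ge1$, $\ T(t)\le t\lceil\log_2t\rceil+4t-1$.
\end{itemize}
In particular, $S(t)\ge(1-o(1))\,t\log t/\log\log t$.
\end{thm}

\begin{ex}
Parts (1) and (2) give the following values.
\begin{center}
\begin{tabular}{c|c|r|r|r}
$q$ & $L$ & $t=q^L$ & Kushnirenko's bound $2t-2$ & lower bound for $S(t)$\\ \hline
4 & 1 & 4 & 6 & 6\\
4 & 2 & 16 & 30 & 36\\
4 & 3 & 64 & 126 & 174\\
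10 & 3 & $1\,000$ & $1\,998$ & $3\,438$\\
10 & 6 & $1\,000\,000$ & $1\,999\,998$ & $5\,217\,030$
\end{tabular}
\end{center}
In the last two rows the number of solutions exceeds $3t$, which is the total number of coefficients and exponents of $g$.
\end{ex}

For reaction networks the theorem reads as follows.

\begin{cor}\label{cor:networks}
Consider rank 1 networks with two species and $t$ reactions.
\begin{itemize}
\item[(1)] Under mass action, a compatibility class contains at most $2t-2$ nondegenerate equilibria.
\item[(2)] Under power-law kinetics with rational exponents, a compatibility class can contain at least $T(t)-1=\Omega(t\log t/\log\log t)$ nondegenerate equilibria. At least $\lfloor(T(t)-1)/2\rfloor$ of them can be asymptotically stable within the class.
\end{itemize}
\end{cor}
\begin{proof}
(1) If one concentration is constant on the class, or the two are proportional, Descartes' rule applies to \eqref{eq:line}. Otherwise, after possibly exchanging the species, the class is parametrized by $z>0$ in one of the two ways
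$$(x_1,x_2)=(\mu_1z,\ \mu_2(1+z)),\qquad (x_1,x_2)=\Big(\frac{\mu_1z}{1+z},\ \frac{\mu_2}{1+z}\Big),$$
with $\mu_1,\mu_2>0$. Multiplying \eqref{eq:line} by a power of $1+z$ gives $g(z,1+z)$ for some $t$-nomial $g$. Theorem \ref{thm:ave} applies.

(2) Take the system constructed in Section \ref{sec:proof1}. In it all $b_k\ge1$, and all zeros of $G$ in $(0,1)$ are simple. Let reaction $k$ have source $(1+p_k/D,\,b_k)$, reaction vector $\operatorname{sign}(c_k)(1,-1)$ and rate constant $|c_k|$. On the class $x_1+x_2=1$ we get $\dot x_1=x_1G(x_1^{1/D})$. The zeros of the right-hand side are simple, so they are alternately stable and unstable.
\end{proof}

Pantea and Voitiuk remark that their proof of the criterion for two equilibria extends to power-law kinetics \cite{PV22}. Corollary \ref{cor:networks} shows that the maximal number of equilibria does depend on whether the exponents are integers, even in its order of growth.

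\subsection{Discussion and past results}\label{sec:disc}

The reduction of a system containing a trinomial to a sum $\sum_kc_kz^{a_k}(1-z)^{b_k}$ with real exponents is due to Li, Rojas and Wang \cite{LRW03}. They proved $S(t)\le2^t-2$, and also $S(3)=5$, which matches the example of Haas \cite{Haas02}. Koiran, Portier and Tavenas used Wronskians to obtain the first polynomial bound, $\frac23t^3+5t$ \cite{KPT15}. It was improved by M\"uller and Regensburger \cite{MR23}, and then by El Hilany and Tavenas \cite{ET24}, who proved for $t\ge3$ that
$$S(t)\le\tfrac13t^3-\tfrac32t^2+\tfrac{25}6t-3.$$
The related problem of intersection multiplicities is studied by Mousseau \cite{Mou26}.

When the trinomial defines a line, Theorem \ref{thm:ave} gives a linear bound. The resulting count of all real intersection points was sharpened by Bihan and El Hilany \cite{BE17}. Avenda\~no observed that his bound fails for real exponents. Theorem \ref{thm:main} shows that no linear bound can replace it, even if only the exponents of one variable are non-integer.

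Recently Bihan \cite{Bih26} and Wang and Wang \cite{WW26} constructed systems in $n$ variables with $n+k+1$ monomials in total and $\binom{n+k}{n}$ positive solutions. Those results bound a different quantity, since no equation is required to be a trinomial. For fixed $n$ they have the same order $k^n$ as Kushnirenko's bound for that setting.

Our proof, which resembles the scheme of \cite{PV22}, uses classical facts about divided differences \cite{dB05} and the use of Rolle's theorem for exponential sums, as in \cite[Part V]{PS76}. The idea of building a superlinear example recursively from terms with restricted supports was suggested by the construction of Wiernik and Sharir for envelopes of segments \cite{WS88}. We use no result from that work. An envelope records only which term is largest, whereas the new sign changes at each step of our recursion come from cancellation among all the terms.

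\begin{rmk}
Part (3) of Theorem \ref{thm:main} bounds $T(t)$ and is not an upper bound for $S(t)$. It shows that a lower bound for $S(t)$ growing faster than $t\log t$ cannot come from part (1). The order of $S(t)$, which lies between $t\log t/\log\log t$ and $t^3$, remains open.
\end{rmk}

\section{Proofs}\label{sec:proofs}

The three parts of Theorem \ref{thm:main} are proved in turn. The main step is Proposition \ref{prop:step}.

\subsection{Proof of Theorem \ref{thm:main} (1): a second variable as a switch}\label{sec:proof1}

The number $T(t)$ is finite by part (3), whose proof is independent of this section. Put $N=T(t)$. There is nothing to prove if $N\le1$, so let $N\ge2$. Take $\phi$ and $u_1,\ldots,u_N$ in normal form.

Choose an integer $E\ge1$ such that all $Ea_k$ are integers, and an integer $P$ such that $p_k=P-Ea_k\ge0$ for all $k$. Put $x_j=e^{-u_j/E}\in(0,1)$. Then
$$x_j^{p_k}=e^{-Pu_j/E}\,e^{a_ku_j}.$$
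For an integer $D\ge1$ put $b_k=\lceil e^{Dv_k/E}\rceil$. Since $v_k>0$, as $D\to\infty$ we have
$$b_k\,x_j^D=(1+o(1))\,e^{D(v_k-u_j)/E}.$$
This tends to $0$ if $u_j>v_k$, and to $\infty$ if $u_j<v_k$. The inequalities
$$1-bz\le(1-z)^b\le e^{-bz}\qquad(0\le z\le1,\ b\ge1)$$
now give
$$(1-x_j^D)^{b_k}\longrightarrow H(u_j-v_k).$$
So the function \eqref{eq:G} satisfies $G(x_j)\to e^{-Pu_j/E}\phi(u_j)$ for each $j$. For large $D$ it takes alternating signs at $x_N<\cdots<x_1$. Lemma \ref{lem:simple} completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:main} (2): sums with many sign changes}

\subsubsection{The recursive step}

We replace each term of a given sum by $q$ terms with nearly equal exponents. The first $q-1$ groups of terms produce $q-1$ translated copies of the given sign pattern. The last group cancels the others almost completely, and what is left is a divided difference of all the exponents. See Figure \ref{fig:step}.

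\begin{figure}[h]
\centering
\begin{tikzpicture}[xscale=2.7]
\draw[->] (0,0)--(5.2,0) node[right]{$u$};
\foreach \i in {0,...,4}{
  \draw (\i,-.1)--(\i,.1);
  \node at (\i,-.35) {\small $\i$};
}
\node at (.5,.4) {\small $\phi(u)$};
\node at (1.5,.4) {\small $-M\phi(u-1)$};
\node at (2.5,.4) {\small $M^2\phi(u-2)$};
\node at (3.5,.4) {\small cancellation};
\node at (4.55,.4) {\small $4t$ new points};
\end{tikzpicture}
\caption{The recursive step for $q=4$. On each of the first three intervals the new sum has the sign pattern of the function shown.}\label{fig:step}
\end{figure}

\begin{prop}\label{prop:step}
Let $q\ge2$ be even and let $N\ge1$ be odd. If $T(t)\ge N$, then
$$T(qt)\ge(q-1)N+qt.$$
\end{prop}
\begin{proof}
Let $\phi(u)=\sum_{k=1}^tc_ke^{a_ku}H(u-v_k)$ and $u_1,\ldots,u_N$ be in normal form. We choose a large number $M$, then a small number $\varepsilon$, and finally a small perturbation of the coefficients.

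\medskip
\noindent{\bf Step 1: copies of the sign pattern.}
For large $M$ and each $k$, let $s_{k,0},\ldots,s_{k,q-1}$ be the numbers of Lemma \ref{lem:geom} for $\rho=Me^{-a_k}$. Let $w_{k,0},\ldots,w_{k,q-1}$ be their weights. As $M\to\infty$,
\begin{equation}\label{eq:wki}
w_{k,i}=(-M)^i\,e^{-ia_k}\,(1+o(1))\qquad(0\le i\le q-2).
\end{equation}
Define
$$\Phi_0(u)=\sum_{k=1}^t\sum_{i=0}^{q-1}c_kw_{k,i}\,e^{a_ku}H(u-v_k-i).$$
Fix $i$ with $0\le i\le q-2$ and consider the point $u_j+i$. All $u_j$ and $v_k$ lie in $(0,1)$. So at this point the terms with second index larger than $i$ vanish, and those with second index smaller than $i$ are switched on. Therefore
$$\Phi_0(u_j+i)=\sum_kc_kw_{k,i}\,e^{a_k(u_j+i)}H(u_j-v_k)+\sum_{i'<i}\sum_kc_kw_{k,i'}\,e^{a_k(u_j+i)}.$$
By \eqref{eq:wki}, the first sum is $(-M)^i(\phi(u_j)+o(1))$ and the second is $O(M^{i-1})$. Fix $M$ so large that
\begin{equation}\label{eq:signs}
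\operatorname{sign}\Phi_0(u_j+i)=(-1)^{i+j-1}\qquad(1\le j\le N,\ \ 0\le i\le q-2).
\end{equation}
Since $N$ is odd, the sign at $u_N+i$ is opposite to the sign at $u_1+i+1$. Hence the $(q-1)N$ points $u_j+i$, in increasing order, form an alternating sequence in $(0,q-1)$. Since $q$ is even, its last value is positive.

\medskip
\noindent{\bf Step 2: separating the exponents.}
The $c_k$ are nonzero, the $a_k$ are distinct, and $q-1$ is odd. So for each $k$ there is a real $\theta_k\ne0$ with
\begin{equation}\label{eq:theta}
\theta_k^{-(q-1)}=c_k\,e^{qa_k}\prod_{l\ne k}(a_k-a_l)^q.
\end{equation}
For $\varepsilon>0$ put
$$\alpha_{k,i}=a_k+\varepsilon\,\theta_k\,s_{k,i}\qquad(1\le k\le t,\ \ 0\le i\le q-1).$$
For small $\varepsilon$ these $qt$ numbers are distinct. Let $W_{k,i}$ be their weights as a single family of $qt$ numbers. Separating the factors with the same index $k$ from the others gives
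$$W_{k,i}=(\varepsilon\theta_k)^{-(q-1)}\,w_{k,i}\,\prod_{l\ne k}\ \prod_{i'=0}^{q-1}(\alpha_{k,i}-\alpha_{l,i'})^{-1}.$$
As $\varepsilon\to0$, the double product tends to $\prod_{l\ne k}(a_k-a_l)^{-q}$. By \eqref{eq:theta},
\begin{equation}\label{eq:limit}
\varepsilon^{q-1}\,W_{k,i}\,e^{-q\alpha_{k,i}}\longrightarrow c_kw_{k,i}.
\end{equation}
Now define a truncated exponential sum with $qt$ terms by
$$\Phi_\varepsilon(u)=\varepsilon^{q-1}\sum_{k=1}^t\sum_{i=0}^{q-1}W_{k,i}\,e^{\alpha_{k,i}(u-q)}H(u-v_k-i).$$
By \eqref{eq:limit}, $\Phi_\varepsilon\to\Phi_0$ pointwise. Fix $\varepsilon>0$ so small that $\Phi_\varepsilon$ also has the signs \eqref{eq:signs}.

\medskip
\noindent{\bf Step 3: unfolding the new zero.}
All knots $v_k+i$ are smaller than $q$. Therefore
$$\Phi_\varepsilon(u)=\varepsilon^{q-1}\sum_{k,i}W_{k,i}\,e^{\alpha_{k,i}(u-q)}\qquad\text{for }u\ge q.$$
Apply Lemma \ref{lem:unfold} with $n=qt$, which is even, and $u_0=q$. After an arbitrarily small change of the $W_{k,i}$, the sum has an alternating sequence of length $qt$ in $(q,\infty)$ whose first value is negative. If the change is small enough, the signs \eqref{eq:signs} are kept. The sequence from Step 1 ends with a positive value, so the two sequences join into one of length $(q-1)N+qt$.
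\end{proof}

\subsubsection{Iteration}

Fix an even $q\ge2$ and define
$$N_0=1,\qquad N_L=(q-1)N_{L-1}+q^L\quad(L\ge1).$$
Every $N_L$ is odd. The function $H(u)$ shows that $T(1)\ge1$. By Proposition \ref{prop:step} and induction, $T(q^L)\ge N_L$. Solving the recurrence gives
$$N_L=\sum_{l=0}^Lq^l(q-1)^{L-l}=q^{L+1}-(q-1)^{L+1}.$$
This is the first claim of part (2). The middle expression also shows that $N_L\ge(L+1)(q-1)^L$.

Now let $t$ be large. Put $q=2\lceil\frac12\log t\rceil$, and let $L$ be the largest integer with $q^{L+1}\le t$. Then
$$L+1=\Big\lfloor\frac{\log t}{\log q}\Big\rfloor=(1+o(1))\frac{\log t}{\log\log t},\qquad \frac{L+1}{q}\longrightarrow0.$$
Since $t/q^L\ge q$, we have $\lfloor t/q^L\rfloor\ge(1-1/q)\,t/q^L$. Using Lemma \ref{lem:super} and the monotonicity of $T$, we obtain
$$T(t)\ \ge\ \Big\lfloor\frac t{q^L}\Big\rfloor N_L\ \ge\ (L+1)\,t\,\Big(1-\frac1q\Big)^{L+1}\ \ge\ (L+1)\,t\,\Big(1-\frac{L+1}q\Big).$$
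The right-hand side equals $(1-o(1))\,t\log t/\log\log t$. \qed

\subsection{Proof of Theorem \ref{thm:main} (3): an upper bound for truncated sums}

For a finite set $K$ of indices with exponents $a_k$, put
$$\mathcal D_K=\prod_{k\in K}\Big(\frac{d}{du}-a_k\Big).$$
The factors commute, and $\mathcal D_K$ annihilates $e^{a_ku}$ for each $k\in K$.

\begin{lem}\label{lem:rolle}
Let $I$ be an interval.
\begin{itemize}
\item[(a)] If $h$ is smooth, then $A(h,I)\le A(\mathcal D_Kh,I)+|K|$.
\item[(b)] If $I_1=I\cap(-\infty,v]$ and $I_2=I\cap(v,\infty)$, then for any function $h$,
$$A(h,I)\le A(h,I_1)+A(h,I_2)\le A(h,I)+1.$$
\end{itemize}
\end{lem}
\begin{proof}
(a) It suffices to treat one factor. Suppose $h$ has an alternating sequence of length $N\ge2$. Apply the mean value theorem to $e^{-au}h$ between consecutive points. This gives an alternating sequence of length $N-1$ for $(e^{-au}h)'=e^{-au}(h'-ah)$.

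(b) An alternating sequence in $I$ splits into one in $I_1$ and one in $I_2$. Conversely, two such sequences can be joined after deleting at most one point.
\end{proof}

Put $B(t)=t\lceil\log_2t\rceil+4t-1$. Part (3) is the case $h=0$, $I=\R$ of the following statement.

\begin{prop}
Let $\phi=\sum_{k\in K}c_ke^{a_ku}H(u-v_k)$ with $|K|=t\ge1$. For every smooth $h:\R\to\R$ and every interval $I$,
$$A(h+\phi,I)\le A(\mathcal D_Kh,I)+B(t).$$
\end{prop}
\begin{proof}
We use induction on $t$.

For $t=1$, split $I$ at the knot. On $I_1$ the function $h+\phi$ equals $h$, and on $I_2$ it equals $h+c_ke^{a_ku}$. The operator $\mathcal D_K$ sends both to $\mathcal D_Kh$. By Lemma \ref{lem:rolle},
$$A(h+\phi,I)\le A(\mathcal D_Kh,I_1)+A(\mathcal D_Kh,I_2)+2\le A(\mathcal D_Kh,I)+3,$$
and $B(1)=3$.

Let $t\ge2$. Let $K_1$ index $t_1=\lceil t/2\rceil$ terms with the smallest knots, and let $K_2$ index the other $t_2=\lfloor t/2\rfloor$ terms. Split $I$ at the largest knot of $K_1$.

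On $I_1$ the terms of $K_2$ vanish. The induction hypothesis and Lemma \ref{lem:rolle}(a) give
$$A(h+\phi,I_1)\le A(\mathcal D_{K_1}h,I_1)+B(t_1)\le A(\mathcal D_Kh,I_1)+t_2+B(t_1).$$
On $I_2$ the terms of $K_1$ add up to the smooth function $h_1=\sum_{k\in K_1}c_ke^{a_ku}$, and $\mathcal D_Kh_1=0$. Applying the induction hypothesis to $h+h_1$ and $K_2$ gives
$$A(h+\phi,I_2)\le A(\mathcal D_{K_2}(h+h_1),I_2)+B(t_2)\le A(\mathcal D_Kh,I_2)+t_1+B(t_2).$$
Adding the two bounds and using Lemma \ref{lem:rolle}(b), we get
$$A(h+\phi,I)\le A(\mathcal D_Kh,I)+B(t_1)+B(t_2)+t+1.$$
Finally, $\lceil\log_2t_i\rceil\le\lceil\log_2t\rceil-1$ for $i=1,2$. Hence
$$B(t_1)+B(t_2)+t+1\le t(\lceil\log_2t\rceil-1)+4t-2+t+1=B(t).\qedhere$$
\end{proof}

\end{document}
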